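\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{question}{Question}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Leb{\mathrm{Leb}}
\def\id{\mathrm{id}}
\def\ord{\mathsf{ord}}
\def\e{\mathsf e}
\def\f{\mathsf f}
\def\p{\mathsf p}
\def\t{\mathsf t}
\def\U{\mathsf U}
\def\P{\mathsf P}
\def\N{\mathcal N}
\def\L{\mathcal L}

\begin{document}
\title{Robust local emergence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On every compact manifold of large dimension we construct a non-empty open set of diffeomorphisms in which \emph{every} map has local emergence of positive order. On a set of positive volume the empirical measures converge, and the points whose limit is $\epsilon$-close to any given measure have volume at most $\exp(-\epsilon^{-\alpha})$. Thus the distribution of the statistics has positive Hausdorff order, and no small perturbation removes this property. We also obtain open sets in which every map is universal: its renormalizations approximate all dynamics of a prescribed dimension. Both results come from a finite system of local maps which simulates itself at a smaller scale while correcting any small smooth perturbation.
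\end{abstract}

\tableofcontents

\section{Introduction and results}

Emergence was introduced by Berger \cite{Be17} to count the statistical behaviours that a dynamical system displays at a given resolution. He conjectured that in many classes of smooth systems this number typically grows faster than any polynomial. Such growth is known to be Baire generic in open sets of surface diffeomorphisms \cite{BB21} and dense in the dissipative Newhouse domain \cite{KNS,BB23}. It is Kolmogorov typical among symplectic maps with a non-degenerate totally elliptic point \cite{BT25}. See \cite{Be26} for a survey.

Emergence is a quantization number, so it can be large for a system with only countably many statistics. The \emph{local} emergence \cite{Be20} is a finer invariant, which vanishes in that case. Helfter's theory of scales \cite{He25} identifies it with the infinite dimensional counterparts of the Hausdorff and packing dimensions of the distribution of the statistics. To our knowledge, the only smooth systems known to have high local emergence for the volume are pseudo-rotations, built by approximation by conjugacy by Berger \cite{Be24} and by Delaporte (see \cite[\S2]{Be26}). These are very special maps, and this leaves the following:

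\begin{question}
Is high local emergence typical in some open set of smooth dynamical systems?
\end{question}

We answer positively, and no exceptional set of maps is needed. So the answer does not depend on the meaning given to the word ``typical''.

\subsection{From emergence to local emergence}

Let $X$ be a compact Riemannian manifold with normalized volume $\Leb$. We endow the space of probability measures on $X$ with the Wasserstein distance $W_1$. Given a diffeomorphism $f$, put:
\[ \e^f_n(x)=\frac1n\sum_{k<n}\delta_{f^k(x)}\qquad\text{and}\qquad \e^f(x)=\lim_{n\to\infty}\e_n^f(x)\ \text{ when the limit exists.}\]
The \emph{emergence} $\mathcal E_f(\epsilon)$ is the least number of measures $\mu_i$ such that
\[\limsup_n\int\min_iW_1(\e_n^f(x),\mu_i)\,d\Leb(x)<\epsilon .\]
Let $\nu_f$ be the image by $\e^f$ of the restriction of $\Leb$ to the set where $\e^f$ is defined. The \emph{lower local order} of a measure $\nu$ at a point $\mu$ is:
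\[\underline\ord_{\rm loc}\nu(\mu)=\liminf_{\epsilon\to0}\frac{\log(-\log\nu(B(\mu,\epsilon)))}{-\log\epsilon}\;.\]
The lower order of local emergence is the integral of $\underline\ord_{\rm loc}\nu_f$ for $\nu_f$. The \emph{Hausdorff order} $\ord_H$ is defined as the Hausdorff dimension, with the gauges $\exp(-\epsilon^{-a})$ in place of $\epsilon^a$. By \cite[Thm B]{He25}, the essential infimum of $\underline\ord_{\rm loc}\nu$ equals $\inf\{\ord_HY:\nu(Y)>0\}$.

\subsection{Results}

\begin{theo}[Main]\label{A}
There exist integers $N_0,r_0$ and $\alpha>0$ such that every compact manifold $X$ of dimension at least $N_0$ carries a smooth diffeomorphism $F$ with the following property. For every diffeomorphism $f$ which is $C^{r_0}$-close to $F$, there is a Borel set $E$ of positive volume on which $\e^f$ is defined and such that, for all small $\epsilon$ and every probability measure $\mu$:
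\[\Leb\{x\in E: W_1(\e^f(x),\mu)<\epsilon\}\le\exp(-\epsilon^{-\alpha})\;.\]
\end{theo}

\begin{coro}\label{B}
For every such $f$:
\begin{enumerate}
\item $\underline\ord_{\rm loc}\nu_f(\e^f(x))\ge\alpha$ for almost every $x\in E$. So the lower order of local emergence is positive, and almost no point of $E$ is in the basin of a physical measure.
\item Every Borel set of measures which contains $\e^f(x)$ for a subset of $E$ of positive volume has Hausdorff order at least $\alpha$.
\item $\liminf_{\epsilon\to0}\log\log\mathcal E_f(\epsilon)/(-\log\epsilon)\ge\alpha$.
\end{enumerate}
\end{coro}

\begin{proof}
Fix $a<\alpha$. The set of $\mu$ with $\nu_f(B(\mu,\epsilon))>\exp(-\epsilon^{-a})$ is covered by at most $\exp(\epsilon^{-a})$ balls of radius $3\epsilon$. Its preimage in $E$ has volume at most $\exp(\epsilon^{-a}-(3\epsilon)^{-\alpha})$. The Borel--Cantelli lemma along $\epsilon=2^{-j}$ gives 1. Item 2 is Helfter's theorem applied to $\e^f_*(\Leb|E)$. Finally, by Markov's inequality, $\mathcal E_f(\epsilon)$ balls of radius $3\epsilon/\Leb(E)$ contain $\e^f(x)$ for half of the volume of $E$. This gives 3.
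\end{proof}

The same construction applies to universal dynamics. Following \cite{Tu15,MT26}, we say that a diffeomorphism $f$ of an $N$-manifold $X$ is \emph{$(p,s)$-universal} if for every $C^s$-map $\Phi:[-1,1]^p\to\R^p$, the map
\[(x_1,\dots,x_N)\in[-1,1]^N\mapsto(\Phi(x_1,\dots,x_p),0,\dots,0)\]
is a $C^s$-limit of maps $\psi^{-1}\circ f^k\circ\psi$, where $k\ge1$ and $\psi:\R^N\to X$ is a $C^s$-embedding. Various forms of universality are known to be locally Baire generic \cite{BD03,Tu15,MT26}. We show that it can hold on an open set.

\begin{theo}\label{C}
For all $p,s\ge1$ there exist $N,r$ such that on every compact manifold of dimension at least $N$ there is a $C^r$-open set of diffeomorphisms, containing smooth ones, all of which are $(p,s)$-universal and satisfy the conclusion of Theorem \ref{A}.
\end{theo}

The dimension and the regularity are large and we do not compute them. The order $\alpha$ is not the maximal possible one, which is $\dim X$, and we say nothing about the orbits outside $E$.

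\subsection{Strategy}

The map $F$ runs a finite program $\U$, with stacks stored in real coordinates as in Moore's work \cite{Mo91}. A perturbation of $F$ adds a small \emph{noise} to each instruction. We show that $\U$ can simulate itself with a much smaller noise, and we iterate. Such hierarchies go back to G\'acs \cite{Ga01}, for cellular automata with random faults.

Our noise is smooth and does not change with time. So it cancels if an operation is repeated in suitably chosen frames. This is the idea of dynamical decoupling in quantum control \cite{VKL,KL05}; Lemma \ref{neg} is close in spirit to \cite{BG21}. In Section \ref{sec3} we combine it with a cocycle argument, as in Weil's local rigidity, to correct any noise which depends only on the instruction being executed.

The true noise depends also on the state of the program, including the counters which drive the correction. \emph{This is the main difficulty.} In Section \ref{sec4} we hide the state in the small digits of one block of coordinates. The noise on that block gets worse, but the noise on all the others improves. Using many blocks in turn gives a net gain, and a Nash--Moser scheme converges.

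In Section \ref{sec5}, an orbit descends through all levels of the hierarchy and reads more and more digits of its initial condition. Each group of digits is displayed forever, as a distribution of sojourn times, at a much coarser level. This gives the local emergence.

\section{Programs and noise}\label{sec2}

\subsection{Programs}

The coordinates of $\R^n$ are called \emph{cells}. They are partitioned into $J$ \emph{blocks} of at least five cells. We also use a variable $d\in\Z$, the \emph{display}. The \emph{gates} are the following maps of $\Z\times\R^n$, each of which changes at most one coordinate:
\begin{itemize}
\item the \emph{affine gates}: the identity, the flips $\f_i:x_i\mapsto-x_i$, the scalings $x_i\mapsto2^{\pm1}x_i$ and $x_i\mapsto 3^{\pm1}x_i$, the translations $\t_i^{\pm1}:x_i\mapsto x_i\pm1$, and the shears $x_i\mapsto x_i+x_j$ for $i\ne j$ in the same block;
\item the \emph{parabolic gates} $\p_i:x_i\mapsto x_i/(1+x_i)$, with inverse $\f_i\p_i\f_i$;
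\item the \emph{ticks} $d\mapsto d\pm1$.
\end{itemize}
An \emph{instruction} is a gate or the \emph{test} of the sign of a cell. A \emph{letter} $\tau$ is a gate, or a test together with an outcome $\pm$. Its map $g_\tau$ is the gate, or the identity for a test. Given a \emph{margin} $\eta\in[1/16,1/8]$, its domain $D_\tau$ is $[-10-\eta,10+\eta]^n$, with the extra condition $|x_i|\le1/2+\eta$ for $\p_i$, and $\pm x_i\in[1/4-\eta,2+\eta]$ for a test of $x_i$.

A \emph{word} $W$ is a finite sequence of letters, executed from left to right. Its \emph{ideal map} $\Phi_W$ is the composition of their maps. Its \emph{partial maps} are the ideal maps of its prefixes. It is \emph{valid} on a set if the orbits of this set respect the domains.

\begin{definition}
A \emph{program} is a finite directed graph in which each vertex, or \emph{state}, carries an instruction. One edge leaves a state carrying a gate, and two edges, labelled $\pm$, leave a state carrying a test. So each edge $e$ has a letter, a map $g_e$ and a domain $D_e$. A \emph{noise} is a family $v$ of $C^r$ vector fields $v_e(d,\cdot)$ on $D_e$, periodic in $d$. It defines the perturbed maps $f^v_e=g_e\circ(\id+v_e)$, and by composition a map $f_W^v$ for each path $W$.
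\end{definition}

The noise does not change the display. We denote by $\|v\|_k$ the supremum of the $C^k$-norms of the $v_e(d,\cdot)$, and by $v^b$ the components of $v$ in the block $b$. With $\Phi^*u=(D\Phi)^{-1}u\circ\Phi$, the \emph{first order noise} of $W=e_1\cdots e_T$ is:
\begin{equation}\label{chain}
\N_W=\sum_{t=1}^T\Phi_{e_1\cdots e_{t-1}}^*v_{e_t}\;,\qquad\text{so that}\qquad\N_{WW'}=\N_W+\Phi_W^*\N_{W'}\;.
\end{equation}
Ideal maps are products over the blocks. Hence $\N_W^b$ depends only on $v^b$.

\subsection{Linearization}

Throughout, $\ell$ is a large parameter. We write $a\lesssim b$ for $a\le2^{o(\ell)}b$, where $o(\ell)$ may depend on $n$, $r$ and the other fixed data, but not on the noise. A constant is \emph{absolute} if it depends on none of these data.

\begin{lemma}\label{lin}
Let $\chi$ be an invertible affine map, $B$ a box with sides $\gtrsim1$ and $B^+$ its $2^{-\ell/2}$-neighbourhood. Let $W$ be a path of length at most $L$, with $L\ge2^\ell$, valid on $\chi(B^+)$. Assume that whenever $\Phi$ is a partial map composed with $\chi$, the maps $\Phi$ and
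\[G(x,y)=\Phi^{-1}(\Phi(x)+y/L)\]
have $C^{r+2}$-norms $\lesssim1$ for $x\in B^+$ and $|y|\le1$. If $\|v\|_1\le L^{-3}$, then $f_W^v\circ\chi=\Phi_W\circ\chi\circ(\id+u)$ on $B$, with:
\[\|u\|_k\lesssim L^2\|v\|_k\quad(k\le r)\;,\qquad\|u-\chi^*\N_W\|_k\lesssim L^4\|v\|_{k+1}^2\quad(k<r,\ \|v\|_{k+1}\le L^{-3})\;.\]
\end{lemma}

\begin{proof}
We have $\id+u=h_T\circ\dots\circ h_1$, where $h_t=\Phi^{-1}\circ(\id+v_{e_t})\circ\Phi=G(\cdot,Lv_{e_t}\circ\Phi)$ and $\Phi$ corresponds to the first $t-1$ edges. The classical composition estimates \cite[Appendix A]{Ho76} give $\|h_t-\id\|_k\lesssim L\|v\|_k$ and $\|h_t-\id-\Phi^*v_{e_t}\|_k\lesssim L^2\|v\|_k^2$. They also give:
\begin{align*}
\|w\circ(\id+u')\|_k&\lesssim\|w\|_k+\|w\|_1\|u'\|_k&&\text{if }\|u'\|_1\le1\;,\\
\|w\circ(\id+u')-w\|_k&\lesssim\|w\|_{k+1}\|u'\|_k&&\text{if }\|u'\|_k\le1\;.
\end{align*}
We apply these with $w=h_t-\id$ and $u'=h_{t-1}\circ\dots\circ h_1-\id$, and sum over $t$.
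\end{proof}

The assumption on $\Phi$ holds with $L=2^{C\ell}$ when $\Phi$ is a composition of a bounded number of maps of two kinds. The first kind are affine maps with derivative $\lesssim1$ and inverse derivative at most $2^{C'\ell}$. The second kind have, together with their inverses, $C^{r+2}$-norm $\lesssim1$. The constant $C$ depends only on $C'$ and on the number of factors of the first kind.

\subsection{From programs to diffeomorphisms}

\begin{lemma}\label{embed}
Let a program, $r\ge1$, $\delta>0$ and a small $\kappa>0$ be given. Every manifold of dimension $n+1$ carries a smooth diffeomorphism $F$ such that the following holds for all $f$ which are $C^{r+1}$-close to $F$. There are disjoint $C^r$-charts $[-35,35]^n\times[-1,1]$, one for each state, in which for every edge $e:q\to q'$ the map $f$ sends $D_e\times[-1,1]$ from the chart $q$ to the chart $q'$ by:
\[(x,y)\mapsto(f_e^v(x),h_e(x,y))\;.\]
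Here $v$ is a noise of margin $1/8$, independent of $d$, with $\|v\|_r<\delta$, and $\|h_e-c_e\|_r\le2\kappa$ for some constants $|c_e|<1/2$.
\end{lemma}

\begin{proof}
Take disjoint boxes $[-40,40]^n\times[-1,1]$ in a ball of the manifold, one for each state. Enlarge the domains $D_e$ to the margin $3/16$. Define $F$ on $D_e\times[-1,1]$ by $(x,y)\mapsto(g_e(x),c_e\pm\kappa y)$, with distinct $c_e$ and the sign chosen to preserve orientation. This embeds finitely many disjoint boxes disjointly. By the disc theorem \cite{Pa60} it extends to a diffeomorphism supported in the ball.

Let $\zeta(x)$ be a cut-off function supported in the enlarged domains, equal to $1$ near the domains of margin $1/8$. Write $Df=\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)$. On $C^r$-maps $S$ from the union of the boxes to $\R^n$, consider the graph transform:
\[S\mapsto\zeta\,A^{-1}\big((CS+D)\,S\circ f-B\big)\;.\]
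For $f=F$ it is linear, of norm $O(\kappa)$. So for $f$ close to $F$ it contracts the unit ball, and its fixed point $S$ is small. The line field $(S,1)$ is $f$-invariant where $\zeta=1$. Give the coordinates $(x,y)$ to the point of height $y$ on the integral curve through $(x,0)$. These coordinates are $C^r$-close to the original ones, and in them $f$ has the stated form.
\end{proof}

\section{Correction of uniform noises}\label{sec3}

Let $V$ be the space of vector fields whose $i$-th component is, for every $i$, a polynomial of degree at most $2$ in $x_i$. The coefficients may depend on $d$ and on the other cells. This space contains the affine fields. It is invariant under pull-back by all gates except the shears.

In this section the bound on the size of the cells is dropped: a word is valid as long as $\p_i$ is applied with $x_i>-1$ and the tested cells lie in the prescribed intervals.

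\begin{definition}
A \emph{uniform noise} assigns to each letter $\tau$ the field $a_\tau+g_\tau^*O$, where $O\in V$ does not depend on $\tau$, and:
\begin{itemize}
\item $a_\tau$ is affine in $x$ if $\tau$ is an affine gate or a tick;
\item $a_\tau\in V$ if $\tau$ is a parabolic gate;
\item $a_\tau\in V+\varrho_\tau\partial_i$ for some function $\varrho_\tau$, if $\tau$ is a test of $x_i$.
\end{itemize}
\end{definition}

The noise of a word is then given by \eqref{chain}. We always regard it as a \emph{linear function of the uniform noise}. So equalities between noises hold for all uniform noises at once, and the words that we build do not depend on the noise. Put $\mu=2^{-\lfloor\ell/10\rfloor}$.

\begin{proposition}\label{correct}
There is an affine field $\xi$, whose coefficients are fixed linear forms in those of the $a_g$ for the affine gates $g$, and for each letter $\tau$ a word $W_\tau$ with ideal map $g_\tau$, such that:
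\begin{enumerate}
\item If $\tau$ is a gate, $W_\tau$ is independent of $\ell$, is valid near $D_\tau$, and $\N_{W_\tau}=g_\tau^*\xi-\xi$. It contains no test. It contains ticks only if $\tau$ is a tick, and then the display takes only its initial and final values.
\item If $\tau$ is a test, $W_\tau$ has $O(\ell)$ letters and no tick, and is valid on $D_\tau$ with the margin reduced by $O(\mu)$. Its instructions do not depend on the outcome of $\tau$, and all its tests have this outcome. For some test $\tau'$ in the same block as $\tau$, the field $\N_{W_\tau}$ has components only in this block and $\|\N_{W_\tau}\|_k=O(\mu\|\varrho_{\tau'}\|_{k+2})$.
\end{enumerate}
All partial maps have the form $\Psi_2\circ S\circ\Psi_1$, where $\Psi_1,\Psi_2$ belong to a fixed finite set and $S$ multiplies one cell by a factor in $[\mu,1]$.
\end{proposition}

\subsection{Designs}

A \emph{pulse} on a set $P$ of cells is the ideal map of a word of flips, scalings, translations and parabolic gates on $P$. To run a word $W$ \emph{under} a pulse $\gamma$ is to execute $\gamma$, then $W$, then $\gamma^{-1}$. A \emph{design} on $P$ is a finite list of pulses $\gamma$ such that the $P$-components of $\sum_\gamma\gamma^*u$ vanish for all $u\in V$.

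\begin{lemma}\label{design}
Let $R$ be a power of $2$. There are designs on $P$ of every large size which are valid on $[-R,R]^P$. There is also a design containing the identity whose pulses are valid on $[-10R,10R]^P$ and send $[-R,R]^P$ into this cube.
\end{lemma}

\begin{proof}
We may assume $R=1$. Start with one cell. Let $\pi$ be the projection of $\mathrm{span}(\partial,x\partial,x^2\partial)$ onto $\R\, x\partial$, so that $\id^*+\f^*=2\pi$. For dyadic $a>0$, the map $\gamma_a(x)=8+x/(1-ax)$ is a pulse valid for $x<1/a$. Indeed $x/(1-ax)$ is conjugate by a scaling to a power of $\p^{-1}$. We have:
\[\gamma_a^*(x\partial)=\big(8(1-ax)^2+x(1-ax)\big)\partial\;.\]
So the pull-backs by the four maps $\pm\gamma_a(\pm x)$ add up to $4(1-16a)\pi$.

For $a=3/32$, these four maps together with $\pm x$ form a design of size $6$. It has the properties required of the second design. Next, the pull-backs by $2x$ (twice), $x/2$ (twice) and $-x$ (five times) add up to $9\pi$. With four copies of the four maps for $a=25/256$, they form a design of size $25$.

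A product of designs on single cells is a design on $P$. The sizes $6^{|P|}$ and $25^{|P|}$ are coprime, and a union of designs is a design.
\end{proof}

A \emph{loop} is a word without ticks or tests whose ideal map is the identity.

\begin{lemma}\label{neg}
Let $B$ be a box whose sides in $P$ are $[-R,R]$, and let $B'$ be obtained by multiplying these sides by $10$. If $S$ is a loop valid on $B'$ with $\N_S\in V$, then some loop valid on $B$ has a noise whose $P$-components are those of $-\N_S$.
\end{lemma}

\begin{proof}
Let $\gamma_1=\id,\gamma_2,\dots$ be the second design of Lemma \ref{design}. Let $Z$ be the concatenation of the loops ``$\gamma_i$ then $\gamma_i^{-1}$'' for $i\ge2$. It is valid on $B'$ and $\N_Z\in V$. Run $SZ$ under each $\gamma_i$ with $i\ge2$. The noise is $\sum_{i\ge2}\gamma_i^*(\N_S+\N_Z)+\N_Z$, and its $P$-components are those of $-\N_S$.
\end{proof}

\subsection{Affine gates}

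The identity letter is a loop with noise $O+a_\id$. By Lemma \ref{neg}, on any box some loop has the opposite noise. We append such a loop to each affine gate $g$. Then $g$ has, on any prescribed box, the affine noise $a_g-g^*a_\id$.

Let $\mathcal A$ be the space of affine fields whose coefficients are linear forms in those of the $a_g$. Let $\L\subset\mathcal A$ consist of the elements which, on every box, are the noise of some loop. By Lemma \ref{neg} it is a group. It is invariant under the group $\Gamma$ generated by the affine gates. Indeed, running a loop $S$ under $g$ gives $g^*\N_S$ plus the noise of ``$g$ then $g^{-1}$'', and the latter is in $\L$.

\begin{lemma}\label{graded}
We have $\L=\bigoplus_Y\mathcal C(Y)\,Y$, where $Y$ runs over the fields $\partial_i$ and $x_j\partial_i$, and each $\mathcal C(Y)$ is a $\Z[1/6]$-module. Moreover $\mathcal C(\partial_i)=\mathcal C(x_i\partial_i)\subset\mathcal C(x_j\partial_i)$ if $i$ and $j$ are in the same block.
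\end{lemma}

\begin{proof}
The pull-back $T$ by $x_k\mapsto2x_k$ multiplies each $Y$ by $1/2$, $1$ or $2$. The operators $(T-1)(2T-1)$ and $(T-1)(T-2)$ are $3$ and $3/4$ times the projections on the eigenspaces of $2$ and $1/2$. On these two eigenspaces, the scalings of $x_k$ act as the multiplications by all numbers $2^a3^b$. So $\L$ splits along the eigenspaces. Doing this for all $k$ separates all the $Y$ except the $x_i\partial_i$, and gives the module structure for them.

If $\sum_ic_ix_i\partial_i\in\L$, applying $\t_i^*-1$ gives $c_i\partial_i\in\L$. Conversely let $c\,\partial_i\in\L$, and fix a box. Let $\varepsilon$ be a small power of $2$ and $\gamma_\pm(x_i)=x_i/(1\pm\varepsilon x_i)$. Run loops of noise $\pm\frac c{4\varepsilon}\partial_i$ under $\gamma_\pm$, and cancel the noise of the pulses by Lemma \ref{neg}. This gives the noise:
\[\frac c{4\varepsilon}\big((1+\varepsilon x_i)^2-(1-\varepsilon x_i)^2\big)\partial_i=c\,x_i\partial_i\;.\]
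This separates the $x_i\partial_i$ and proves the equality. Finally a shear pulls $x_i\partial_i$ back to $(x_i+x_j)\partial_i$.
\end{proof}

Two words for the same element of $\Gamma$ have the same noise modulo $\L$. So the noise defines a cocycle $z:\Gamma\to\mathcal A/\L$, that is, $z(g\circ h)=h^*z(g)+z(h)$. We show that it is a coboundary $g^*\xi-\xi$.

The flips generate a finite $2$-group and $2$ is invertible on $\mathcal A/\L$. By averaging, we may subtract a coboundary so that $z$ vanishes on the flips. As $\t_i$ commutes with $\f_j$ for $j\ne i$, the class $z(\t_i)$ involves only $\partial_i$ and the $x_j\partial_j$. The relation $(\f_i\t_i)^2=\id$ removes the latter, so $z(\t_i)=c_i\partial_i$. We subtract the coboundary of $\sum_i c_ix_i\partial_i$, which vanishes on the flips. Now $z$ vanishes on the flips and on the integer translations.

Let $g$ be a shear or a scaling by $2$ or $3$. It commutes with $-\id$ on each block, so $z(g)=\sum c_{ij}x_j\partial_i$ with $i,j$ in the same block. As $g$ has integer entries, $g\t_jg^{-1}$ is an integer translation, hence $\t_j^*z(g)=z(g)$. Thus $c_{ij}\in\mathcal C(\partial_i)$, and $z(g)=0$ by Lemma \ref{graded}.

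We have found $\xi\in\mathcal A$ such that, after adding a loop, each affine gate $g$ has noise $g^*\xi-\xi$ on any prescribed box. From now on we replace $\N_W$ by $\N_W-(\Phi_W^*\xi-\xi)$. This still satisfies \eqref{chain}, is unchanged when $\Phi_W=\id$, and is still in $V$ for parabolic gates and ticks. The affine gates now have zero noise.

\subsection{Parabolic gates and ticks}

\begin{fact}\label{commute}
Let $h$ commute with the pulses on $P$. Assume that $h$ and $h^{-1}$ are given by words with noise in $V$, and that the noise of the pulses is in $V$ with zero $P$-components. Then $h$ is given by a word with noise in $V$ and zero $P$-components.
\end{fact}

\begin{proof}
Take designs of sizes $a+1$ and $a$. Run alternately $h$ under the pulses of the first design and $h^{-1}$ under those of the second.
\end{proof}

We prove by induction on $k$ that each $\p_i$ is given, on any compact box in $\{x_i>-1\}$, by a word whose noise is in $V$ and has zero components $1,\dots,k$. Assume this for $k-1$. All the words formed below then have zero components $1,\dots,k-1$. By Fact \ref{commute} with $P=\{k\}$, it suffices to treat $\p=\p_k$.

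Write $x=x_k$. Fix a word for $\p$, valid for $x\in[-3/4,3]$ and for the other cells in the given box. Let $u=(c_0+c_1x+c_2x^2)\partial$ be the $k$-th component of its noise. Let $\L'$ be the set of $k$-th components of the noises of loops which are valid for $x$ near $0$ and are made of this word and of affine gates on $x$ alone.

By Lemma \ref{neg} with small $R$, this set is a group. It is invariant under the scalings and under $\p$, and each of its elements stays in $\L'$ under all small enough dyadic translations. As in Lemma \ref{graded}, it splits along $\partial$, $x\partial$ and $x^2\partial$. The formula $\p^*\partial=(1+x)^2\partial$ and the small translations show that the three groups of coefficients are the same $\Z[1/6]$-module $\mathcal C$.

The relation $\p(\p(x))=\p(2x)/2$ shows that $\L'$ contains:
\[\big(\tfrac32c_0+(2c_0+c_1)x+(c_0+c_1)x^2\big)\partial\;.\]
So $c_0,c_1\in\mathcal C$. In the relation $\p(x+1)=\frac12+\frac12\p(x/2)$, the noises of the two sides have constant terms $c_0+c_1+c_2$ and $2c_0$. So $c_2\in\mathcal C$, and $u\in\L'$. Adding a loop, we get a word for $\p$ with zero $k$-th component, valid near $x=0$. The identity $\p(x)=2^j\p^{2^j}(2^{-j}x)$, with $j$ large, extends it to any compact subset of $\{x>-1\}$. This ends the induction.

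All pulses now have zero noise. Fact \ref{commute}, with $P$ the set of all cells, corrects the ticks. This proves item 1 of Proposition \ref{correct}.

\subsection{Tests}

To test $x_i$, choose another cell $x_j$ in its block. Let $T$ be the word which runs the test of $x_j$ under each pulse of a design on all the cells except $x_j$. Its noise is $(c+\tilde\varrho)\partial_j$, where $c\,\partial_j\in V$ and $\tilde\varrho$ is a finite sum of compositions of $\varrho_{\tau'}$ with pulses.

The map $H:x_j\mapsto x_i+\mu x_j$ is given by a word with $O(\ell)$ letters and zero noise, and so is $H^{-1}$. The word ``$H$, then $T$, then $H^{-1}$'' tests the sign of $x_i$, up to $O(\mu)$. Its noise is $\mu^{-1}(c+\tilde\varrho)\circ H\ \partial_j$. By Taylor's formula in $\mu x_j$, this is an element of $V$ along $\partial_j$, plus a field of $C^k$-norm $O(\mu\|\varrho_{\tau'}\|_{k+2})$. Running this word under each pulse of a design on $x_j$ removes the first term. This ends the proof of Proposition \ref{correct}. \qed

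\section{Self-simulation}\label{sec4}

\subsection{The interpreter}

Let $A$ be an integer, which will be fixed together with $J$ in Proposition \ref{iterate}. A \emph{stage} is a pair $(\ell,j)$, where $\ell$ is a power of $2$ and $0\le j<AJ$. It is followed by $(\ell,j+1)$, or by $(2\ell,0)$ if $j=AJ-1$. Its \emph{controller} is the block $b\equiv j$ modulo $J$. The other blocks and their cells are \emph{protected}.

Put $Q_k=2^{2^k}$. The stage $(Q_k,0)$ is the \emph{$k$-th marked stage}. A \emph{pattern} for this stage is an element $\beta\in\{0,1\}^{m_k}$, where $m_k=Q_{k-1}/4$. The other stages have the empty pattern. An \emph{input} $w$ consists of a stage, a pattern for it and the table of a program.

In \S\S\ref{zoomsec}--\ref{proofsec} and \S\ref{entry} we describe a program $\P_w$ for each input. A state of $\P_w$ consists of an integer modulo $2^\ell$, a counter at most $6^\ell$ and $o(\ell)$ further bits. It will be plain from the description that a single Turing machine $\mathcal T$ computes the instruction and the successors of a state $s$ from $(w,s)$, in time $\ell^{O(1)}$. It uses space at most $C_0\ell$ for large $\ell$, where $C_0$ is absolute. We also let $\mathcal T$ accept any word of gates as an input; the program is then the cycle which repeats this word.

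We now define one program $\U$ which runs all the $\P_w$. A cell serves as a stack: to push the bit $\pm$, apply $x\mapsto x/3\pm1$; to pop it, test the cell and apply the inverse map. A stack is opened on a cell with value in $[-8,8]$ by dividing by $8$ and pushing a bottom marker. Closing the stack restores the value. Two stacks simulate the tape of $\mathcal T$.

For each block $b$, the program $\U$ has a distinguished state $q_b$. The state $s$ of $\P_w$ with data $x$ is represented by $q_b$ and $\iota_s(x)$. Here the affine map $\iota_s$ opens a stack on the first cell of $b$ and pushes a self-delimiting code of $s$, and then of $w$. The sets $\iota_s([-8,8]^n)$ are disjoint. An \emph{interpreter step} is a path from $q_b$ to $q_b$, not visiting $q_b$ in between, which does the following with stacks in the block $b$ only.
\begin{enumerate}
\item It computes the instruction of $s$. It moves $(w,s)$ to a cell that this instruction does not involve, closes the other stacks and executes the instruction. Then it computes the next state and moves the string back.
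\item It runs an \emph{idle routine}, which reads only $w$. At an unmarked stage this is one \emph{wait}, that is, a fixed countdown without ticks. At the $k$-th marked stage there are $m_k+1$ identical waits, during which the display is shifted by:
\[0,\quad(2+\beta_1)Q_{k-1},\quad(4+\beta_2)Q_{k-1},\quad\dots,\quad(2m_k+\beta_{m_k})Q_{k-1}\;.\]
Between the waits, ticks raise the shift to its next value, and at the end they bring it back to $0$. These portions are the \emph{transits}.
\end{enumerate}
The length of a wait is polynomial in $\ell$. It is chosen to be at least $\ell^3$ times the total length of the step outside the waits. From now on the table in $w$ is that of $\U$. This is not circular: $\mathcal T$ does not depend on the table, and $\U$ depends only on $\mathcal T$ and $n$.

Given a noise $v$ on $\U$ and an edge $e$ of $\P_w$ leaving $s$, let $u_e$ be the pull-back by $\iota_s$ of the first order noise of the corresponding interpreter step. The step has $\ell^{O(1)}$ edges. It acts on the protected cells only through $g_e$, and stacks only contract the data. Hence for each protected block $b'$:
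\begin{equation}\label{soft}
\|u_e^{b'}\|_k\lesssim\|v^{b'}\|_k\;.
\end{equation}
The first order noise of a path of $\P_w$ is given by \eqref{chain} in terms of the $u_e$. The stacks contract by at most $2^{C\ell}$, with $C$ absolute.

\subsection{Statement and iteration}

\begin{proposition}\label{sim}
There are absolute constants $\Lambda>1>\theta$ such that the following holds for large $\ell$. Let $w$ be an input with parameter $\ell$ and controller $b$. Let $v$ be a noise on $\U$ of margin $\eta$, of period dividing $2^\ell$, with $\|v\|_3\le\Lambda^{-\ell}$. Then there are affine maps $\chi_{q,d}$, paths $W_{e,d}$ of $\U$ from $q_b$ to $q_b$, and a noise $v'$ on $\U$ of margin $\eta-\ell^{-2}$, all $2^\ell$-periodic in $d$, such that:
\begin{enumerate}
\item[(S1)] If the edge $e:q\to q'$ sends the display $d$ to $d'$, so does $W_{e,d}$, and $f^v_{W_{e,d}}\circ\chi_{q,d}=\chi_{q',d'}\circ f_e^{v'}$ on $D_e$.
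\item[(S2)] $\|v'\|_r\le\Lambda^\ell\|v\|_r$. If $k+3\le r$ and $\|v\|_{k+3}\le\Lambda^{-\ell}$, then for every protected block $b'$:
\[\|v'^{\,b'}\|_k\le\theta^\ell\|v^{b'}\|_{k+3}+\Lambda^\ell\|v\|_{k+3}^2\;,\qquad\|v'^{\,b}\|_k\le\Lambda^\ell\|v^b\|_{k+3}+\Lambda^\ell\|v\|_{k+3}^2\;.\]
\item[(S3)] The sets $\chi_{q,d}([-11,11]^n)$, for the different $q$ and $d\bmod2^\ell$, are disjoint subsets of $[-10,10]^n$. An orbit along $W_{e,d}$ meets them in the state $q_b$ only at its two ends. Moreover $\|D\chi_{q,d}\|\le2^{-\ell}$ and $\|D\chi_{q,d}^{-1}\|\le\Lambda^\ell$.
\item[(S4)] Each $W_{e,d}$ is a concatenation of interpreter steps, between which the display is $d$ or $d'$. They execute tick instructions only if $e$ is a tick. The lengths of the $W_{e,d}$ are at most $\Lambda^\ell$ and agree up to a factor $1+1/\ell$.
\item[(S5)] The perturbed partial maps of $W_{e,d}$, composed with $\chi_{q,d}$, have Lipschitz constants $\lesssim1$. All but a proportion $1/\ell$ of them are $2^{-\ell/2}$-Lipschitz.
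\end{enumerate}
\end{proposition}

Before proving this proposition, let us iterate it. Start from a stage $(\ell_0,0)$ which is not marked. Number the successive stages by $t\ge0$, with parameters $\ell_t$. Given patterns and a noise $v_0$ of margin $1/8$ independent of $d$, let $v_{t+1}$ be the noise obtained from $v_t$ at stage $t$.

\begin{proposition}\label{iterate}
Let $J$, and then $A$, be large absolute constants. For every $s\ge3$ there is $r$ such that, if $\ell_0$ is large and $\|v_0\|_r\le2^{-A\ell_0}$, then for all patterns the noises $v_t$ are defined for all $t$ and $\|v_t\|_s\le2^{-A\ell_t/2}$.
\end{proposition}

\begin{proof}
Choose $J$ with $\Lambda\theta^{J-1}\le1/16$. Consider $J$ consecutive stages with the same $\ell$, starting with $\|v\|_{k+3J}\le\epsilon\le2^{-(A-1)\ell}$. Each block is the controller once. By (S2), the intermediate norms are at most $(2\Lambda^\ell)^J\epsilon$. If $A$ is large, the final $C^k$-norm is at most:
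\[16^{-\ell}\epsilon+J(2\Lambda^\ell)^{3J}\epsilon^2\le4^{-\ell}\epsilon\;.\]
Put $K=AJ\log_2\Lambda$ and $j=s+3AJ$, and take $r\ge2(A+K)j$. Assume that at the stage $(\ell,0)$ we have $\|v\|_0\le2^{-A\ell}$ and $\|v\|_r\le2^{K\ell}$. By interpolation $\|v\|_j\le2^{-(A-1)\ell}$. We apply the above estimate $A$ times. At the stage $(2\ell,0)$ we get $\|v\|_0\le2^{-2A\ell}$, and $\|v\|_r\le2^{K\ell}\Lambda^{AJ\ell}=2^{2K\ell}$. So the assumption propagates. The total loss of margin $\sum_t\ell_t^{-2}$ is less than $1/16$ for large $\ell_0$.
\end{proof}

\subsection{Instructions at a small scale}\label{zoomsec}

We now describe $\P_w$. Its state always contains the display modulo $2^\ell$, updated at each tick. Put $\lambda=6^{-\ell}$ and $\rho=\lambda^3$. Simulated data $x$, which range over a fixed compact set, are stored as $\lambda x_i$ in the protected cells and as $\rho x_i$ in the controller.

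To \emph{hide} a symbol on a cell of the controller, $\P_w$ pushes a code for it, of fixed length $O(\log\ell)$, and multiplies the cell by $\rho$. To \emph{reveal} it, $\P_w$ does the opposite, reading the code into its state. A cell will never carry more than two hidden symbols.

An instruction on $x$ is performed as follows. The cells of the controller that it involves must carry no hidden symbol. They are brought to the scale $\lambda$ beforehand, and back to the scale $\rho$ afterwards. These cells and the protected ones are called \emph{active}.
\begin{itemize}
\item A linear gate or a tick is executed once.
\item For $\p_i$, execute $\p_i$ exactly $6^\ell$ times. Indeed $\p^{1/\lambda}(\lambda x)=\lambda\p(x)$.
\item For a test, multiply the cell by $6^\ell$, test it, and divide it by $6^\ell$.
\item For a translation by $\sigma=\pm1$, we use the identity:
\[x+\sigma=2\big(\tfrac32(\tfrac x3+\sigma)-\sigma\big)\;.\]
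Its two translations are applied to $x/3$ and to $x/2+3\sigma/2$. Substitute the identity into itself, to depth $\ell$. This writes $x\mapsto x+\sigma$ as a product of scalings and of $2^\ell$ unit translations, indexed by $\omega\in\{2,3\}^\ell$. The translation $\omega$ is applied to $\kappa_\omega x+c_\omega$, where $\kappa_\omega=(\omega_1\cdots\omega_\ell)^{-1}$ and $|c_\omega|\le3$. For each $\omega$ in turn, $\P_w$ multiplies all the active cells by the integer $\kappa_\omega/\lambda$, executes the unit translation, and divides back. It uses one prime factor at a time, so that the scales of the active cells stay comparable.
\end{itemize}
These procedures, and the hiding or revealing of a symbol, are the \emph{elementary operations}. In \S\S\ref{zoomsec}--\ref{hidesec} noises are read in the variable $x$, and only their protected components are considered. A field is \emph{negligible} if for $k+3\le r$ its component in each protected block $b'$ has $C^k$-norm $\lesssim(5/6)^\ell\|v^{b'}\|_{k+3}$.

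\begin{lemma}\label{zoom}
Up to a negligible field, the first order noise of an elementary operation is a field $a$ which depends only on the display and on the path followed in $\P_w$. In particular it does not depend on the symbols which stay hidden. Moreover:
\begin{itemize}
\item for affine gates, ticks, hiding and revealing, $a$ is affine, with coefficients $\lesssim\lambda^{-2}\|v\|_1$;
\item for parabolic gates, $a\in V$;
\item for a test of $x_i$, $a\in V+\varrho\,\partial_i$. If $x_i$ is in the protected block $b'$, then $\|\varrho\|_{k+2}\lesssim\|v^{b'}\|_{k+3}$, and otherwise $\varrho=0$.
\end{itemize}
\end{lemma}

\begin{proof}
At each moment, an inactive cell holds a number determined by the path, plus a function of $x$ and of the hidden symbols which is $O(\rho)$ with all its derivatives. We replace this function by $0$ in the argument of each $u_e$. There are $\lesssim\lambda^{-1}$ edges, and the pull-back multiplies the protected components by $O(\lambda^{-1})$. By \eqref{soft} the total error is $\lesssim\rho\lambda^{-2}\|v^{b'}\|_{k+1}$, which is negligible.

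Suppose that the active cells are at the scale $\kappa$ around a point $c$. The field $\kappa^{-1}u_e(c+\kappa x)$ is affine up to $O(\kappa\|u_e\|_{k+2})$ in $C^k$-norm. It is a polynomial of degree $2$ up to $O(\kappa^2\|u_e\|_{k+3})$. The first expansion also applies to the edges which bring a cell of the controller from the scale $\rho$ to the scale $\lambda$, with $\kappa=\lambda$.

Linear gates, ticks, hiding and revealing use $O(\ell)$ edges with $\kappa=\lambda$, so the first expansion suffices. For a translation, the sum of the scales over all edges is $\lesssim\sum_\omega\kappa_\omega=(5/6)^\ell$, so it suffices again. For $\p_i$ we use the second expansion, $6^\ell$ times with $\kappa=\lambda$. The main terms are pull-backs of quadratic fields by M\"obius maps in $x_i$, so they lie in $V$.

For a test, the cell $x_i$ is at a scale $\kappa\in[\lambda,1]$ and the other active cells at the scale $\lambda$. For the components other than $i$, we expand to first order in those other cells, and get a term of $V$ and a negligible one. The $i$-th component of a scaling edge is the constant $\kappa^{-1}u_e(0)$, plus a term of $C^{k+2}$-norm $O(\|u_e\|_{k+3})$ that we put in $\varrho$. The $i$-th component of the test edge, for which $\kappa=1$, is put in $\varrho$ as well.
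\end{proof}

\subsection{Hiding the state}\label{hidesec}

\begin{lemma}\label{hide}
Let $\P'$ be a program with $\ell^{O(1)}$ states, run on data which stay in a fixed compact set and at a fixed distance from the poles. Its edges can be performed by paths of $\P_w$ whose first order noises form, up to negligible fields, a uniform noise. Each path has a bounded number of elementary operations. Its length depends only on the letter and lies between $6^\ell$ and $O(6^\ell)$.
\end{lemma}

\begin{proof}
Number five cells of the controller from $1$ to $5$. To each instruction $I$ assign a cell $c(I)\in\{1,2,3\}$ that $I$ does not involve. A \emph{record} is a pair $(I,s)$, with the instruction $I$ (possibly with an outcome) hidden on the cell $5$ and a state $s$ of $\P'$ hidden on the cell $c(I)$. Between two edges of $\P'$, the record of the current state is hidden, and the state of $\P_w$ contains nothing but the display modulo $2^\ell$.

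To perform an edge, $\P_w$ reveals $I$, performs $I$ on the data, hides the resulting letter $\tau$ on the cell $5$ and forgets it. By Lemma \ref{zoom}, the noise of this part is a field $a_\tau$ of the required kind, which does not depend on $s$. It remains to update the record. We use three subroutines:
\begin{itemize}
\item \emph{Copy} reveals a record and hides it twice;
\item \emph{Next} reveals a record $(\tau,s)$ and hides the record of the successor of $s$;
\item \emph{Erase} reveals a record.
\end{itemize}
Each of them forgets the record before returning. Take designs $(\gamma_i)_{i\le a}$ and $(\gamma_i')_{i\le a+1}$ on the protected cells, valid on the range of the data. For $i=1,\dots,a$, run Copy under $\gamma_i$, Next under $\gamma'_i$, and Erase under $\gamma_i$. Finally run Next under $\gamma'_{a+1}$. The net effect is to update the record.

The position in this list is part of the state of $\P_w$ during the pulses. It is hidden on the cell $4$ before each subroutine, and revealed afterwards. So all the calls of a given subroutine follow the same path of $\P_w$. By Lemma \ref{zoom} they have the same affine noise, and the pull-backs of this noise add up to zero over a design.

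What remains is the noise of the pulses, and of hiding and revealing the position. During these operations the records stay hidden. So this noise is a field $O\in V$ which depends neither on $s$ nor on $\tau$. The total is $a_\tau+g_\tau^*O$. The length is at least $6^\ell$ because the pulses contain parabolic gates.
\end{proof}

\subsection{Proof of Proposition \ref{sim}}\label{proofsec}

Let $\P'$ be obtained from $\U$ by replacing each edge of letter $\tau$ by the word $W_\tau$ of Proposition \ref{correct}, followed by $\ell^3$ copies of $W_\id$. The words for the two outcomes of a test have the same instructions, so $\P'$ is a program. Its data stay in a fixed compact set. The program $\P_w$ runs $\P'$ as in Lemma \ref{hide}, and $\U$ runs $\P_w$. This defines the paths $W_{e,d}$.

Let $\chi^0_{q,d}$ be the affine map which scales the data, hides the record of $q$, and applies the map $\iota_s$ of the corresponding state $s$ of $\P_w$. The ideal map of $W_{e,d}$ is $\chi^0_{q',d'}\circ g_e\circ(\chi^0_{q,d})^{-1}$. Its length is $\lesssim6^\ell$.

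Each partial map composed with $\chi^0_{q,d}$ is obtained in three moves. First comes a partial map from Proposition \ref{correct}. Then comes a map in a compact family, made of part of a pulse or of a gate. Last comes an affine map with derivative $\lesssim1$ and inverse derivative at most $2^{C\ell}$, with $C$ absolute. So Lemma \ref{lin} applies with $L=2^{C'\ell}$, where $C'$ is absolute.

Let $\xi$ be the field given by Proposition \ref{correct} for the uniform noise of Lemma \ref{hide}, and keep only its protected components. Its coefficients are $\lesssim\lambda^{-2}\|v\|_1$. We put $\chi_{q,d}=\chi^0_{q,d}\circ(\id+\xi(d,\cdot))$ and define $v'$ by (S1). Lemma \ref{lin} gives the bound on $\|v'\|_r$. It also shows that, up to a term of $C^k$-norm at most $\Lambda^\ell\|v\|^2_{k+3}$, the field $v'_e$ equals:
\[(\chi^0_{q,d})^*\N_{W_{e,d}}+\xi-g_e^*\xi\;.\]
The component of this field in the controller is bounded trivially, by $\Lambda^\ell\|v^b\|_k$.

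In a protected block $b'$, two contributions remain by Proposition \ref{correct}. There are $\ell^{O(1)}$ negligible fields, which the pull-backs multiply by $O(\mu^{-1})$. For tests there is also the term $O(\mu\|\varrho\|_{k+2})$. The total is:
\[\lesssim\big((5/6)^\ell\,2^{\ell/10}+2^{-\ell/10}\big)\|v^{b'}\|_{k+3}\;.\]
This gives (S2) with $\theta=0.95$.

By Lemma \ref{lin}, a perturbed orbit lies at each time in the ideal image of a slightly larger box. The state $q_b$ occurs only between interpreter steps, and then the position determines the state of $\P_w$. That state tells whether we are between two edges of $\P'$. If we are, the position determines the hidden record, hence the state of $\P'$. This gives (S3).

The $\ell^3$ copies of $W_\id$ make up all but a proportion $O(\ell^{-2})$ of the interpreter steps. The lengths of these steps agree up to a factor $1+O(\ell^{-3})$. This gives (S4). The word $W_\id$ contains no test, so during its copies the data are at a scale at most $\max\kappa_\omega=2^{-\ell}$, up to a constant. This gives (S5). \qed

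\section{Local emergence and universality}\label{sec5}

Fix $s\ge3$, and take $J,A,r,\ell_0$ as in Proposition \ref{iterate}. Let $n=\dim X-1\ge5J$. Let $F$ be given by Lemma \ref{embed} for $\U$, with $\delta=2^{-A\ell_0}$, and let $f$ be $C^{r+1}$-close to $F$. We call \emph{level $t$} the program $\U$ with the noise $v_t$. It depends on the patterns of the stages before $t$. By (S1), an edge at level $t$ is performed by a piece of orbit of $f$, which we call a \emph{$t$-step}.

\subsection{Drawing the patterns}\label{entry}

It remains to describe one part of $\P_w$, the \emph{entry}. It reads the next pattern from the data and starts the next stage. Since the domains of a test are separated by a gap, reading many bits directly would lose almost all the volume. We first sharpen the test.

\begin{fact}\label{shear}
Let $\psi$ be a linear combination, with dyadic coefficients, of functions $x/(1+ax)$ with $a$ dyadic and $|a|\le1/4$. For $i\ne j$ in a block, $x_j\mapsto x_j+\psi(x_i)$ is the ideal map of a word. This word is valid, with all values in $[-8,8]$, when $|x_i|\le1$ and the initial and final values of $x_j$ are in $[-4,4]$.
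\end{fact}

\begin{proof}
Divide $x_j$ by a large power of $2$, and multiply it back at the end. For each term, conjugate a power of a shear by a scaling of $x_i$ and by the pulse $x_i/(1+ax_i)$.
\end{proof}

Consider the odd function:
\[\sigma(x)=\frac{3x}2-\frac{8x^3}{16-x^2}=\frac{19x}2-\frac{4x}{1-x/4}-\frac{4x}{1+x/4}\;.\]
On $[0,1]$ it satisfies $\min(4x/3,2/3)\le\sigma(x)<1$. Let $x_1,x_2$ be in the same block. The exchange of these cells is a product of shears and flips. So by Fact \ref{shear}, the map $(x_1,x_2)\mapsto(\sigma(x_1)+x_2,\ell^{-2}x_1)$ is given by a word.

To \emph{read the sign} of $x_1$, multiply $x_2$ by $\ell^{-2}$, iterate this map $O(\log\ell)$ times, test $x_1$, and undo the iterations and the scaling. This is valid when $1/\ell\le|x_1|\le1$ and $|x_2|\le1$, since the iterations bring $|x_1|$ into $[1/2,1]$ without changing its sign. The partial maps and their inverses have $C^{r+2}$-norms $\exp(O(\log^2\ell))\lesssim1$.

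Let $\iota_w$ be the map $\iota_s$ for the initial state $s$ of the entry of $\P_w$. Let $m\le\sqrt\ell$ be the length of the patterns of the next stage, and $b^+$ its controller. The entry does the following.
\begin{enumerate}
\item It repeats $m$ times: read the sign of $x_1$, store it as a bit, and apply $x_1\mapsto2x_1-\mathrm{sign}(x_1)$. This gives a pattern $\beta$, hence the next input $w^+$. The data have undergone an affine map $T_\beta$ of Jacobian $2^m$.
\item It applies $\iota_{w^+}$ to the data.
\item It scales the data as in \S\ref{zoomsec}, hides the record of the state $q_{b^+}$, and starts running $\P'$ with display $0$.
\end{enumerate}
Let $G_\beta\subset[-1,1]^n$ be the box of points which produce $\beta$, whose $m$ tested values satisfy $|x_1|\ge2/\ell$, and whose image by $T_\beta$ is in $[-1+1/\ell,1-1/\ell]^n$. The complement of $\bigcup_\beta G_\beta$ in $[-1,1]^n$ has volume $O(\ell^{-1/2})$.

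Lemma \ref{lin} applies on $G_\beta$ with $L=2^{C\ell}$, and $\|D\iota_{w^+}^{-1}\|\le2^{C\ell}$, where $C$ is absolute. The noise is at most $2^{-A\ell/2}$ and $A$ is large. So the perturbed entry sends $\iota_w(x)$, for $x\in G_\beta$, to
\[\chi_{q_{b^+},0}\circ\iota_{w^+}\circ T'_\beta(x)\;,\qquad\text{where }\|T'_\beta-T_\beta\|_1\le2^{-\ell}\;.\]
This is a starting point for the entry of the next stage, at the next level. The map $T'_\beta$ is an embedding of $G_\beta$ into $[-1,1]^n$, with Jacobian $2^m(1+O(2^{-\ell}))$.

Let $E_0$ be the set of $x\in[-1,1]^n$ which, starting at stage $0$, fall in some $G_\beta$ at every stage. Let $E$ be the set $\iota_{w_0}(E_0)\times[-1,1]$ in the chart of Lemma \ref{embed} for the distinguished state of the first controller. Each point of $E$ determines a pattern $\beta^k$ for every marked stage $k$.

\begin{lemma}\label{mass}
The set $E$ has positive volume. The points of $E$ with prescribed patterns up to $\beta^k$ have volume $O(2^{-\sum_{k'\le k}m_{k'}})$, the sum being over the marked stages.
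\end{lemma}

\begin{proof}
For prescribed patterns, the composition of the successive maps $T'_\beta$ is injective, with values in $[-1,1]^n$. Its Jacobian is at least half of the number of possible choices of these patterns. This gives the second claim. Summing over the choices, it also shows that the volume lost at stage $t$ is $O(\ell_t^{-1/2})$. The total loss is small if $\ell_0$ is large.
\end{proof}

\subsection{Convergence of the empirical measures}

Fix a point of $E$. For every $t$, its orbit is eventually a concatenation of $t$-steps. By (S4), for $t\le t'$ the number of $t$-steps in a $t'$-step is constant up to a factor $1+O(1/\ell_t)\le2$. The display at level $t$ is the sum of the current shifts of the marked stages of index at least $t$.

\begin{fact}\label{transit}
The shift of the $k$-th marked stage stays in $[0,Q_k-Q_{k-1}]$. Outside the transits of this stage it is a multiple of $Q_{k-1}$. If this stage has index at least $t$, then up to any time the proportion of the $t$-steps which belong to its transits is at most $2Q_k^{-3}$.
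\end{fact}

\begin{proof}
The first two claims follow from the definition of the idle routine and from (S4). Each idle routine starts with a wait which is at least $Q_k^3$ times as long as all its transits together. This gives the last claim.
\end{proof}

\begin{lemma}\label{converge}
The measure $\e^f(x)$ exists for every $x\in E$.
\end{lemma}

\begin{proof}
Let $\varphi$ be a Lipschitz function on $X$. Fix $t\ge1$ and put $Q=2^{\ell_{t-1}}$. The \emph{type} of a $t$-step is its edge together with its initial display modulo $Q$.

Two $t$-steps of the same type follow the same path at level $0$. Apply (S5) at stage $t-1$, and its first half at the earlier stages. Outside a proportion $2/\ell_{t-1}$ of the time, the $x$-coordinates of the two orbits are at distance $\lesssim2^{-\ell_{t-1}/2}$. The maps $h_e$ contract the coordinate $y$, so the $y$-coordinates are also close on average. Hence the mean of $\varphi$ over a $t$-step is determined by its type, up to an error which tends to $0$ as $t\to\infty$. The durations of the $t$-steps agree up to a factor $2$. So it suffices to show that all limit points of the frequencies of the types are within $O(1/\ell_t)$ of one law, in total variation.

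Take $t'>t$ so large that $Q$ divides $Q_{k-1}$ for every marked stage $k$ of index at least $t'$. Consider a $t'$-step which is in no transit of these stages. It is not a tick, and its display is $0$ modulo $Q$. Pick one of its $t$-steps by choosing uniformly a sub-step at each level from $t'-1$ down to $t$. By (S4), this law is within $O(1/\ell_t)$ of the uniform law.

The law changes by $O(1/\ell_t)$ if at each level we choose only among the sub-steps which belong to a wait. With this rule, the edge is uniformly distributed along the countdown of stage $t$. The display modulo $Q$ is a sum of independent shifts, one for each marked stage of index in $[t,t')$, each uniformly distributed over the waits of that stage. So the law of the type does not depend on the $t'$-step. By Fact \ref{transit}, the $t'$-steps that we left out have proportion $O(1/\ell_{t'})$.
\end{proof}

\subsection{Proof of Theorem \ref{A}}

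\begin{lemma}\label{separate}
There is an absolute constant $C_1$ such that the following holds for large $k$. If $x,x'\in E$ have the same patterns before the $k$-th marked stage and different patterns at this stage, then $W_1(\e^f(x),\e^f(x'))\ge Q_k^{-C_1}$.
\end{lemma}

\begin{proof}
Let $t-1$ be the index of the stage $(2^k,0)$. It precedes the $k$-th marked stage, so $x$ and $x'$ have the same levels up to $t$. Composing the maps $\chi$ gives affine charts $\Psi_{q,d}$ from level $t$ to level $0$. They depend on $d$ modulo $2^{2^k}=Q_k$. We have $\sum_{t'<t}\ell_{t'}\le2AJ\,2^k$. So by (S3) and (S4), there is an absolute constant $C$ such that $\|D\Psi_{q,d}^{-1}\|\le Q_k^C$ and the $t$-steps have durations in $[T,2T]$, for some $T\le Q_k^C$.

The sets $\Psi_{q,d}([-11,11]^n)$ are disjoint. An orbit made of $t$-steps visits one of them only at the beginning of a $t$-step with state $q$ and display $d$ modulo $Q_k$. Both facts follow from (S3) by induction on the level.

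Call \emph{digit} of $d$ the integer $\lfloor(d\bmod Q_k)/Q_{k-1}\rfloor$. By Fact \ref{transit}, the shifts of the marked stages $k'<k$ add up to less than $Q_{k-1}$. Outside their transits, those of the stages $k'>k$ are multiples of $Q_k$. So, except for a proportion $O(Q_k^{-3})$ of the $t$-steps, the digit is the shift of the $k$-th marked stage divided by $Q_{k-1}$.

Let $\beta\ne\beta'$ be the patterns of $x$ and $x'$ at this stage. Choose $i$ with $\beta_i\ne\beta'_i$, and put $a=2i+\beta_i$. Along the orbit of $x$, the $t$-steps with digit $a$ have lower frequency at least $\frac1{4(m_k+1)}-O(Q_k^{-3})\ge Q_k^{-1}$. Along the orbit of $x'$, their upper frequency is $O(Q_k^{-3})$.

Take a Lipschitz bump function equal to $1$ on $[-10.5,10.5]^n$ and supported in $[-11,11]^n$. Transport it by each chart $\Psi_{q,d}$ with digit $a$, and add up the results. Multiply by a cut-off function of $y$ equal to $1$ on $[-3/4,3/4]$. We obtain a function $\varphi$ on $X$ with Lipschitz constant $O(Q_k^C)$, and:
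\[\int\varphi\,d\e^f(x)\ge\frac1{2TQ_k}\;,\qquad\int\varphi\,d\e^f(x')=O\Big(\frac1{TQ_k^3}\Big)\;.\]
This gives the lemma with $C_1=2C+2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Lemmas \ref{mass} and \ref{converge}, the set $E$ has positive volume and $\e^f$ is defined on it. Given a small $\epsilon$, let $k$ be the largest integer with $2\epsilon\le Q_k^{-C_1}$. Consider the points $x\in E$ with $W_1(\e^f(x),\mu)<\epsilon$. By Lemma \ref{separate}, their pattern $\beta^k$ is determined by the earlier ones. Summing the bound of Lemma \ref{mass} over the earlier patterns, their volume is $O(2^{-m_k})$. Moreover:
\[m_k=\tfrac14Q_{k+1}^{1/4}\ge\tfrac14(2\epsilon)^{-1/(4C_1)}\;.\]
The theorem follows with $\alpha=1/(5C_1)$, $N_0=5J+1$ and $r_0=r+1$, where $r$ corresponds to $s=3$.
\end{proof}

\subsection{Proof of Theorem \ref{C}}

We keep the construction, with blocks of at least $\max(5,2p)$ cells and with the given $s$, which we may assume to be at least $3$. Let $\Phi$ be the map to be approximated. After a linear rescaling, it is defined on a small cube and takes small values. Let $x=(x_1,\dots,x_p)$ and $z=(z_1,\dots,z_p)$ be distinct cells of one block.

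The map $\Phi$ is a $C^s$-limit of polynomial maps. A polynomial is a constant plus a linear combination of powers of forms $x_1+\sum_{j\ge2}a_jx_j$, with small dyadic $a_j$. Taking divided differences in $a$ at $0$, each power $u^k$ with $k\ge1$ is a $C^s$-limit of linear combinations of the functions $u/(1+au)$. So Fact \ref{shear} and the shears give words whose ideal maps are arbitrarily close to $(x,z)\mapsto(x,\Phi(x))$. To obtain them, first contract $z$, then insert the constant terms by halvings and translations, and then add the other terms. We next exchange $x$ and $z$, and contract all the cells except the first $p$. The resulting word $W$ has an ideal map as close as we wish to $(\Phi(x),0)$.

Give $W$ as an input to $\mathcal T$. Then $\U$ has a closed path with ideal map $\iota\circ\Phi_W\circ\iota^{-1}$, for a fixed affine map $\iota$. Choose any patterns. By Proposition \ref{iterate} we have $\|v_t\|_s\to0$. So at level $t$, the perturbed map of this path, read through $\iota$, is a map $g_t$ which converges to $\Phi_W$ in the $C^s$-topology. By (S1), an iterate $f^{T_t}$ acts on the $x$-coordinates of Lemma \ref{embed} as $\Psi_t\circ g_t\circ\Psi_t^{-1}$. Here $\Psi_t$ is affine, $\|D\Psi_t\|\to0$ and $T_t\to\infty$.

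It remains to control the coordinate $y$. Write its value after $j$ iterations as a function $Y_j$ of the current $x$-coordinate and of the initial value of $y$. Then:
\[Y_{j+1}(f_e^v(x),y)=h_e(x,Y_j(x,y))\;.\]
Take $\kappa$ small in Lemma \ref{embed}. Since $\|h_e-c_e\|_r\le2\kappa$, an induction shows that the $Y_j$ are bounded in the $C^s$-norm, and that their derivatives involving $y$ are $O(2^{-j})$. As $\|D\Psi_t\|\to0$, the function $(u,y)\mapsto Y_{T_t}(\Psi_t\circ g_t(u),y)$ differs from a constant $y_t$, with $|y_t|\le3/4$, by a term which tends to $0$ in the $C^s$-norm.

Hence in the chart $(u,y')\mapsto(\Psi_t(u),y_t+y'/8)$, the map $f^{T_t}$ converges to $(\Phi_W(u),0)$. We undo the initial rescaling and reparametrize the chart outside a large box, so that it is defined on $\R^{n+1}$. This gives the required renormalizations. \qed

\end{document}
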